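\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\title{Free groups of Dehn twists invisible to the Fukaya category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Keating proved that the Dehn twists in two non-isomorphic Lagrangian spheres generate a free group if their Floer cohomology has rank at least two. In every dimension $2n\geq 6$ we construct Weinstein manifolds, with vanishing second cohomology, in which two twists generate a free group although the rank is zero or one, or although the spheres are isomorphic. It follows that the symplectic mapping classes acting trivially on the Fukaya category can contain a free group of infinite rank.
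\end{abstract}
\maketitle

\section{Introduction}
This paper shows that two Dehn twists which commute, or braid, on the Fukaya category may satisfy no relation at all in the symplectic mapping class group. As a consequence, the action of this group on the Fukaya category can have a large non-abelian kernel.
\vspace{2mm}

A Lagrangian sphere $S$ in a symplectic manifold $W$ determines a compactly supported symplectomorphism $\tau_S$, its \emph{Dehn twist}. Twists in disjoint spheres commute, and twists in spheres with one transverse intersection point satisfy the braid relation. On a surface, Ishida \cite{ISH} proved that two twists generate a free group whenever the geometric intersection number is at least two.

In higher dimensions the natural replacement for this number is the rank of Floer cohomology. Seidel \cite{SEI1,SEI2} identified the action of $\tau_S$ on the Fukaya category with an algebraic twist $T_S$. Building on this, Keating \cite{KEA} proved that $\tau_{S_0}$ and $\tau_{S_1}$ generate a free group if $HF^*(S_0,S_1)$ has rank at least two and the spheres are not isomorphic objects.

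Three cases remain: rank zero, rank one, and isomorphic spheres. In these cases the algebraic twists commute, braid or coincide, respectively \cite{ST}. One may ask whether the Dehn twists have to follow this pattern, or at least have to satisfy some relation. Our first result says that they do not.

\begin{thm}\label{thm1}
Let $n\geq 3$ and $r\in\{0,1\}$. There is a Weinstein manifold $W$ of dimension $2n$, with $H^2(W;A)=0$ for every abelian group $A$, which contains Lagrangian spheres $S_0,S_1$ such that
\begin{itemize}
\item $HF^*(S_0,S_1;\IZ)\cong\IZ^r$,
\item $\tau_{S_0}$ and $\tau_{S_1}$ generate a free subgroup $F_2$ of rank two of $\pi_0\Symp_c(W)$.
\end{itemize}
The group stays free if isotopies are not required to have compact support.
\end{thm}

The underlying general problem is how much of $\pi_0\Symp_c(W)$ is detected by the Fukaya category. The action is faithful on the braid groups of type $A$ Milnor fibres \cite{KS} and on Keating's free groups. For closed surfaces of higher genus the category even recovers the mapping class group \cite{AS}.

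Write $\Gamma(\phi)\subset W^-\times W$ for the graph of $\phi\in\Symp_c(W)$, and $\Delta$ for the diagonal. We call $\phi$ \emph{Floer-trivial} if, over every field,
\begin{itemize}
\item $\phi(L)\cong L$ in the Fukaya category $\cF(W)$ for all closed exact Lagrangian branes $L$,
\item $\Gamma(\phi)\cong\Delta$ in the derived wrapped Fukaya category $D\cW(W^-\times W)$.
\end{itemize}
The graph plays the role of a Fourier--Mukai kernel, so the second condition expresses triviality at the level of bimodules.

\begin{thm}\label{thm2}
In Theorem \ref{thm1}, every element of the commutator subgroup of $F_2$ is Floer-trivial if $r=0$. These elements are also isotopic to the identity through compactly supported diffeomorphisms. If $r=1$, every element of the kernel of the standard map from $F_2$ to the braid group $B_3$ is Floer-trivial. In both cases the Floer-trivial classes in $\pi_0\Symp_c(W)$ contain a free group of infinite rank.
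\end{thm}

Since $H^2(W;A)=0$, the manifold $W$ has no non-trivial $B$-fields or background classes, and its symplectic form has no non-exact deformations. So the kernel cannot be removed by twisting the Fukaya category of $W$ in any of these ways.

\subsection{Two consequences}
Take $r=0$ and abbreviate $\tau_i=\tau_{S_i}$. The first consequence settles the third case left out by Keating's theorem.

\begin{cor}\label{cor1}
The spheres $\tau_0^k(S_1)$, $k\in\IZ$, are smoothly isotopic to each other and are isomorphic in $\cF(W)$ over every field. Their Dehn twists freely generate a free subgroup of $\pi_0\Symp_c(W)$.
\end{cor}

The second shows that Floer-trivial classes can force complicated dynamics.

\begin{cor}\label{cor2}
The class $\tau_0\tau_1\tau_0^{-1}\tau_1^{-1}\in\pi_0\Symp_c(W)$ is Floer-trivial and smoothly trivial. Each of its representatives has topological entropy at least $4\log 3$.
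\end{cor}

Our methods give nothing in dimension four. The manifolds $W$ have fundamental group $\IZ$. There are simply connected examples too, but their second cohomology does not vanish (Remark \ref{rem:sc}).

\subsection{Strategy of the proofs}
We plumb two spheres along a region in the exterior of a knot. Their Floer complex is then a Morse complex of this region. A knot exterior is a homology circle, so we can arrange that the integral Floer cohomology is $0$ or $\IZ$.

Loops in the region bound discs in both spheres, and thus give classes in the second homology of the plumbing $W_0$. A $B$-field on $W_0$ therefore acts as a local system on the knot exterior. If its holonomy is a root of the Alexander polynomial, the twisted Floer cohomology is large. We use a cube root of unity in $\IF_4$.

Next we attach handles to $W_0$ which kill its second homology, but only reduce it modulo $3$ in a double cover. The $B$-field survives in that cover, and Keating's ping-pong argument applied there gives Theorem \ref{thm1}.

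For Theorem \ref{thm2} we use a Lagrangian cobordism that presents the graph of $\tau_S$ as a mapping cone. A dimension count shows that this cone depends only on the isomorphism class of $S$.

\subsection{Relation to other work}
The closest earlier result is Keating's theorem, whose inequality and ping-pong argument we use. She points out in \cite[Remark 1.3]{KEA} that Fukaya-theoretic tools seem unlikely to reach isomorphic spheres. Dimitroglou Rizell and Evans \cite{DE} showed that reparametrizing a sphere can change its twist, although it does not change the object. The resulting classes come from a finite group of homotopy spheres.

Harris \cite{HAR}, Murphy and Siegel \cite{MS} and Siegel \cite{SIE} used non-exact deformations and twisted coefficients to reveal rigidity that ordinary Floer theory misses. Our $B$-field differs in that it is of finite order and exists only on a cover. Plumbings of $3$-spheres along a circle, rather than along a knot exterior, were studied by Smith and Wemyss \cite{SW}.

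The cobordism in section \ref{sec4} is due to Mak and Wu \cite{MW}. That cobordisms give cone decompositions was proved by Biran and Cornea \cite{BC}; we need Bosshard's version for non-compact ends \cite{BOS}.

\subsection{Structure of the text}
Section \ref{sec2} constructs $W$. Section \ref{sec3} computes the Floer cohomology of the two spheres and adapts Seidel's exact triangle to $B$-fields. Section \ref{sec4} compares the graphs of twists in isomorphic spheres. The results above are proved in section \ref{sec5}. The appendix contains the rank inequality for spherical twists.

\section{Plumbing along a Knot Exterior}\label{sec2}
Fix $n\geq 3$ and $r\in\{0,1\}$. All Weinstein manifolds are completions of Weinstein domains, and we use the same letter for both. Lagrangian spheres are parametrized by the standard sphere.

\subsection{The knot}
Let $M=S^n$. If $n=3$, take the connected sum of two trefoils in $M$. If $n>3$, take its iterated Artin spin, a knotted $(n-2)$-sphere with the same group. The exterior $E\subset M$ of this knot has
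$$\pi_1(E)=\langle x,y,z\mid xyx=yxy,\ xzx=zxz\rangle,$$
where $x,y,z$ are meridians. In the interior of $E$ choose a subset $E_-$ as follows. For $r=0$ it is a closed tubular neighbourhood of a meridian, and for $r=1$ it is a closed ball.

Let $\zeta\in\IF_4$ be either root of $t^2+t+1$. Let $\chi\colon H_1(E)\to\IF_4^\times$ send the meridian to $\zeta$, and regard $\chi$ as a local system.

\begin{lem}\label{lem:knot}
We have $H^*(E,E_-;\IZ)\cong\IZ^r$ and $\dim H^*(E,E_-;\chi)\geq 4$.
\end{lem}

\begin{proof}
By Alexander duality the inclusion of a meridian in $E$ is a homology equivalence. This proves the first claim.

As $\zeta\neq1$, we have $H^0(E;\chi)=0$. A crossed homomorphism $\pi_1(E)\to\IF_4$ is given by values $a_x,a_y,a_z$ on the generators, subject to
$$(1-\zeta+\zeta^2)(a_x-a_y)=0=(1-\zeta+\zeta^2)(a_x-a_z).$$
These conditions are empty in $\IF_4$. The principal crossed homomorphisms form a line, so $\dim H^1(E;\chi)=2$. The Euler characteristic of $E$ is zero, hence $\dim H^*(E;\chi)\geq4$.

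If $r=0$, then $H^*(E_-;\chi)=0$ and we are done. If $r=1$, the restriction $H^*(E;\chi)\to H^*(E_-;\chi)$ is zero, so the relative group has dimension $\dim H^*(E;\chi)+1$.
\end{proof}

\subsection{The plumbing}\label{sec:plumb}
Choose a Morse function $f\colon M\to\IR$ with
$$E_-=\{f\leq-1\}\qquad\text{and}\qquad E=\{f\leq1\}$$
which has no critical points where $1\leq|f|\leq3$. Choose a metric for which $f$ is Morse--Smale. The region $U=\{|f|\leq1\}$ is connected, because it is obtained from $M$ by removing tubular neighbourhoods of submanifolds of codimension at least two.

Let $h\colon\IR\to\IR$ be a smooth function which vanishes on $[-1,1]$ and has positive derivative elsewhere. We take $h$ so that $h\circ f$ is $C^2$-small. In the $(s,\sigma)$-plane, extend the graph $\sigma=h'(s)$ over $[-2,2]$ to a smooth embedded curve $C$. We require that the added parts lie in $\{2\leq|s|\leq3,\ \sigma>0\}$ and end in vertical rays on the lines $s=\pm3$. Then
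$$N=\{\sigma\,df_q\mid (f(q),\sigma)\in C\}\subset T^*M$$
is a Lagrangian submanifold. Over $\{|f|<2\}$ it is the graph of $d(h\circ f)$, and it meets the zero section exactly in $U$. Outside a large disc bundle $D^*M$ it is the cone over a Legendrian $\Lambda\cong\{|f|=3\}$.

Put $Q=\{|f|\geq3\}$ and attach $D^*Q$ to $D^*M$ along $\Lambda\cong\partial Q$. This amounts to attaching one Weinstein handle for each handle of $Q$ relative to its boundary, see \cite[Section 2]{EGL}. The result is a Weinstein domain $W_0$ which deformation retracts onto $D^*M\cup_\Lambda Q$. It contains the closed Lagrangian submanifolds
$$S_0=M\qquad\text{and}\qquad S_1=(N\cap D^*M)\cup_\Lambda Q.$$
There is a diffeomorphism $S_1\cong M$ which near $U$ is the bundle projection. So both are spheres, and both are exact. Their intersection is $U$, and their tangent spaces agree along $U$.

\begin{lem}\label{lem:top}
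The domain $W_0$ is simply connected and $c_1(W_0)=0$. The Mayer--Vietoris boundary map of $S_0\cup S_1$ gives an isomorphism $\partial\colon H_2(W_0)\to H_1(U)$.
\end{lem}

\begin{proof}
The set $N\cap D^*M$ deformation retracts onto $U$. Hence $S_0\cup(N\cap D^*M)\subset D^*M$ is a homotopy equivalence. Attaching $Q$ to both spaces shows that $S_0\cup S_1\subset W_0$ is one too. The claims about $\pi_1$ and $H_2$ follow, since $U$ is connected and the spheres are $2$-connected.

Over $S_0\cup S_1$ the bundle $TW_0$ is the complexification of the real bundle $TS_0\cup TS_1$, so $2c_1=0$. As $W_0$ is simply connected, $H^2(W_0;\IZ)$ is torsion-free.
\end{proof}

We define $b_0\in H^2(W_0;\IF_4^\times)=\Hom(H_2(W_0),\IF_4^\times)$ as the composite
\begin{equation}\label{eq:b0}
H_2(W_0)\overset{\partial}{\longrightarrow}H_1(U)\longrightarrow H_1(E)\overset{\chi}{\longrightarrow}\IF_4^\times .
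\end{equation}

\subsection{Removing the second cohomology}
The group $\IF_4^\times$ has order three. We use this to hide $b_0$ in a double cover.

\begin{prop}\label{prop:W}
One can attach Weinstein handles to $W_0$ to obtain a domain $W$ with the following properties.
\begin{itemize}
\item $\pi_1(W)\cong\IZ$, and $H^2(W;A)=0$ for every abelian group $A$.
\item The connected double cover $\widetilde W$ carries a class $b\in H^2(\widetilde W;\IF_4^\times)$ which restricts to $b_0$ on one of the two lifts of $W_0$.
\end{itemize}
\end{prop}

\begin{proof}
Attach a $1$-handle to get $W_1\simeq W_0\vee S^1$. If $g$ generates $\pi_1(W_1)$, then
$$\pi_2(W_1)=H_2(W_0)\otimes\IZ[g^{\pm1}].$$
Let $A_1,\ldots,A_m$ generate $H_2(W_0)$. We attach $3$-handles along the classes $(2-g)A_j$.

To see that this is possible, note that $W_1$ is built from its boundary by handles of index at least $n\geq3$. So these classes are represented by maps $S^2\to\partial W_1$. Since $c_1(W_1)=0$, the contact distribution pulls back to a trivial complex bundle of rank $n-1\geq2$. It therefore contains the trivial bundle $TS^2\otimes\IC$, with trivial complement. By Gromov's $h$-principle \cite[Chapter 7]{CE} the classes are represented by isotropic immersions with trivial symplectic normal bundle. Generically these are disjoint embeddings, and we attach handles along them.

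The resulting domain $W$ has $\pi_1(W)\cong\IZ$. Setting $g=1$ shows that $H_2(W)=0$. The first property now follows from the universal coefficient theorem. In the double cover,
$$H_2(\widetilde W)=H_2(W_0)\otimes\IZ[g]/(g^2-1,\,2-g)=H_2(W_0)\otimes\IZ/3,$$
and the inclusion of one lift of $W_0$ induces reduction modulo $3$. The homomorphism \eqref{eq:b0} factors through this reduction. Let $b$ be any class inducing the resulting homomorphism on $H_2(\widetilde W)$.
\end{proof}

From now on we identify $W_0$ with this lift, so that $S_0$ and $S_1$ also lie in $\widetilde W$.

\section{Floer Theory with a $B$-field}\label{sec3}
In this section $X$ is a Weinstein manifold of dimension $2n\geq6$ with $c_1(X)=0$, and $b\in H^2(X;\IF_4^\times)$.

\subsection{The twisted Fukaya category}
We recall the standard construction (compare \cite{CHO,SIE}), which we need only for spheres. Choose a normalized singular cocycle $\beta$ representing $b$. For every Lagrangian sphere $L$ choose a $1$-cochain $\gamma_L$ with $\delta\gamma_L=\beta|_L$. It exists and is unique up to a coboundary, because $L$ is $2$-connected. A polygon $u$ with boundary arcs $\partial_ju$ on spheres $L_j$ gets the weight
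$$\beta(u)\prod_j\gamma_{L_j}(\partial_ju)^{-1}\in\IF_4^\times .$$
The weight is invariant under homotopies fixing the asymptotics and is multiplicative under gluing. Weighted counts therefore define an $A_\infty$-category $\cF_b(X)$ over $\IF_4$, whose objects are graded Lagrangian spheres. Write $\rk_b(K,L)$ for the dimension of its morphism space $HF^*_b(K,L)$. As usual, this number is symmetric and invariant under Lagrangian isotopies, and $HF_b^*(L,L)\cong H^*(S^n;\IF_4)$.

\subsection{The Floer cohomology of the two spheres}
\begin{prop}\label{prop:HF}
Let $X$ be one of $W_0$, $W$ and $\widetilde W$. Then $HF^*(S_0,S_1;\IZ)\cong\IZ^r$. If $b$ restricts to $b_0$ on $W_0$, then $\rk_b(S_0,S_1)\geq4$.
\end{prop}

\begin{proof}
Let $\eta\geq0$ be a function supported in $(-2,2)$ and positive on $[-1,1]$. Define $h_\epsilon$ by $h_\epsilon'=h'+\epsilon\eta$ and $h_\epsilon(0)=0$, and put $F_\epsilon=h_\epsilon\circ f$. Replacing $h'$ by $h'_\epsilon$ in the curve $C$ gives a Lagrangian isotopy $S_1^\epsilon$ of $S_1$. For $\epsilon>0$ the function $F_\epsilon$ is Morse--Smale, with the same critical points and unparametrized gradient lines as $f$. The sphere $S_1^\epsilon$ meets $S_0$ transversely, in the critical points of $f$ that lie in $U$.

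We use Floer's theorem \cite{FLO}. Let $F$ be a $C^2$-small Morse--Smale function on $M$, and let $J_t$ be the push-forward of the metric almost complex structure on $T^*M$ under fibrewise translation by $t\,dF$. Then the $J_t$-holomorphic strips between the zero section and the graph of $dF$ are regular, and they are exactly the maps
\begin{equation}\label{eq:strip}
u(s,t)=t\,dF_{q(s)},\qquad q\text{ a gradient line of }F.
\end{equation}
With the spin structures induced from $M$, this identifies the integral Floer complex with the Morse complex, see \cite{ABO}.

Fix a compact neighbourhood $\mathcal U\subset D^*M$ of $U$ lying over $\{|f|<2\}$. Extend Floer's almost complex structures for $F_\epsilon$ from $\mathcal U$ to $X$, smoothly in $\epsilon\geq0$ and of contact type at infinity. We claim that for small $\epsilon>0$ all strips $u$ between $S_0$ and $S_1^\epsilon$ lie in $\mathcal U$.

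Since $U$ is connected, the energy of $u$ is the difference of two values of $F_\epsilon|_U$. So it is $O(\epsilon)$. The strips stay in a fixed compact set by the maximum principle, and the data vary in a compact family. The mean value inequality \cite[Section 4.3]{MCS} then shows that $\sup|du|\to0$ as $\epsilon\to0$, uniformly in $u$. Thus each path $u(s,\cdot)$ is short. As it joins $S_0$ to $S_1^\epsilon$, it lies close to $S_0\cap S_1=U$. This proves the claim.

So every strip has the form \eqref{eq:strip}. Conversely, a gradient line between critical points in $U$ stays in $U$, and its strip lies in $\mathcal U$. Near $U$ the spin structures of $S_0$ and $S_1^\epsilon$ are both restrictions of the unique spin structure of $M$. Hence the signs are the same as in $T^*M$. Up to shift and duality, the integral Floer complex is therefore the Morse complex computing $H^*(E,E_-;\IZ)$.

It remains to find the weights. The ratio $\gamma_{S_0}/\gamma_{S_1}$ is a $1$-cocycle on $U$. Let $\ell$ be a loop in $U$, bounding discs $D_0\subset S_0$ and $D_1\subset S_1$. By \eqref{eq:b0}, the value of the cocycle on $\ell$ is $b_0(D_0-D_1)=\chi(\ell)$. Letting $\epsilon\to0$ deforms the strip \eqref{eq:strip} to the degenerate strip $q(s)$, whose weight is $(\gamma_{S_0}/\gamma_{S_1})(q)^{\pm1}$. After rescaling the generators, the weighted complex is thus the Morse complex with coefficients in $\chi^{\pm1}$. Lemma \ref{lem:knot} applies to both signs and completes the proof.
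\end{proof}

\subsection{The exact triangle}
For objects $S$ and $L$ of an $A_\infty$-category, the algebraic twist is
$$T_S(L)=\Cone\big(hom(S,L)\otimes S\to L\big).$$
Seidel's theorem \cite[Corollary 17.17]{SEI2} states that $\tau_S(L)\cong T_S(L)$ in the derived Fukaya category, for a Lagrangian sphere $S$ and a closed exact brane $L$. We need the same statement with weights.

\begin{prop}\label{prop:triangle}
For graded Lagrangian spheres $S,L\subset X$ we have $\tau_S(L)\cong T_S(L)$ in $D\cF_b(X)$.
\end{prop}

\begin{proof}
Seidel's proof, in \cite[Section 17]{SEI2} and \cite{SEI1}, has two steps. We check that each of them is compatible with the weights.

The first step constructs a morphism $T_S(L)\to\tau_S(L)$. It consists of a cocycle $c\in CF(L,\tau_SL)$ and a null-homotopy of
$$\mu^2(c,\cdot)\colon CF(S,L)\to CF(S,\tau_SL).$$
Both count sections of Lefschetz fibrations over a disc with boundary punctures, with fibre $X$ and the single vanishing cycle $S$. For the null-homotopy one uses a one-parameter family of such fibrations.

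Each total space is homotopy equivalent to $X\cup_SD^{n+1}$, so $b$ extends to it uniquely. Each boundary condition is a family of spheres over an interval, so the cochains chosen at its two ends extend over it. Thus sections have weights, which are again homotopy invariant and multiplicative under gluing. The required identities come from counting the ends of one-dimensional moduli spaces, and the weight is constant on each component. The end of the family at which a disc containing the critical point splits off contributes nothing, for dimension reasons. So the identities hold for the weighted counts.

The second step shows that the morphism is an isomorphism. This means that for each object $K$ the complex with underlying space
$$\big(CF(S,L)\otimes CF(K,S)\big)\oplus CF(K,L)\oplus CF(K,\tau_SL)$$
is acyclic. Seidel uses a twist with thin support and isotopes $K$ so that the generators of the middle summand correspond bijectively to those of the two outer summands. With respect to the action filtration, the leading part of the differential is the resulting short exact sequence. All other terms have higher order for energy reasons, which do not involve the weights.

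Each non-zero leading coefficient counts a moduli space of low energy curves. This space is identified, directly or by a cobordism of moduli spaces, with a single constant triangle or horizontal section. In the weighted count the coefficient $1$ is therefore replaced by the weight of that curve, which is a unit. The leading part is still exact, so the complex is still acyclic.
\end{proof}

\begin{cor}\label{cor:ineq}
For Lagrangian spheres $S,K,L\subset X$ and every integer $k\neq0$,
\begin{align*}
\rk_b(S,\tau_S^kL)&=\rk_b(S,L),\\
\rk_b(K,\tau_S^kL)+\rk_b(K,L)&\geq\rk_b(K,S)\,\rk_b(S,L).
\end{align*}
\end{cor}

\begin{proof}
For $k>0$, Proposition \ref{prop:triangle} gives $\tau_S^k(L)\cong T_S^k(L)$ by induction, and we apply Lemma \ref{lem:alg}. For $k<0$, apply the positive case to the sphere $\tau_S^kL$ and the exponent $-k$.
\end{proof}

\section{Cobordisms and Graphs}\label{sec4}
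Again let $X$ be a Weinstein manifold of dimension $2n\geq6$ with $c_1(X)=0$. In this section there is no $B$-field, and we work over an arbitrary field.

\subsection{Graphs as objects}
Fix a grading and a spin structure on the diagonal $\Delta\subset X^-\times X$. For $\phi\in\Symp_c(X)$ the graph $\Gamma(\phi)$ agrees with $\Delta$ outside a compact set. We have $H^i(X,\partial X)=0$ for $i\leq2$ and any coefficients. So the primitive, the grading and the spin structure extend uniquely from infinity, and $\Gamma(\phi)$ is an object of $\cW(X^-\times X)$. Likewise $\phi$ has a unique grading that is trivial at infinity, and with this grading it acts on $\cF(X)$.

\subsection{The graph of a Dehn twist}
We use the following two results.
\begin{itemize}
\item Mak and Wu \cite[Theorem 1.1(1) and Section 6]{MW}: For a Lagrangian sphere $S$, the surgery of $S\times S$ and $\Delta$ along their clean intersection is Hamiltonian isotopic to $\Gamma(\tau_S)$. Its trace is a connected Lagrangian cobordism with these three ends. The trace is homotopy equivalent to $(S\times S)\cup_S\Delta$. Away from a compact subset of $X^-\times X$ it is the product of $\Delta$ with a curve in $\IC$.
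\item Bosshard \cite[Theorem 1.1 and Sections 3.5.2, 4.7]{BOS}: Let $Y$ be a Liouville manifold. A connected exact Lagrangian cobordism in $\IC\times Y$, with a brane structure and with conical ends $L_0,L_1,L_2$ in counterclockwise order, gives an isomorphism $L_0\cong\Cone(L_2[-1]\to L_1)$ in $D\cW(Y)$. This applies to traces of surgeries along compact connected clean intersections.
\end{itemize}

\begin{lem}\label{lem:cone}
Let $\phi,\psi\in\Symp_c(X)$, and give $P=\psi^{-1}(S)\times\phi(S)$ the grading for which $\Hom^*(P,\Gamma(\phi\psi))$ starts in degree zero. Then $\Hom^0(P,\Gamma(\phi\psi))$ is one-dimensional. If $m$ is a non-zero element, then
$$\Gamma(\phi\tau_S\psi)\cong\Cone\big(m\colon P\to\Gamma(\phi\psi)\big)$$
up to a shift that does not depend on $S$.
\end{lem}

With the opposite convention for the order of the ends, $m$ points the other way. Nothing below changes apart from the direction of the arrows.

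\begin{proof}
Apply $\psi^{-1}\times\phi$ to the cobordism of Mak and Wu. We get the trace $V$ of a surgery, with ends $P$, $\Gamma(\phi\psi)$ and $\Gamma(\phi\tau_S\psi)$. For $i\leq2$ and any coefficients,
$$H^i(V,\Gamma(\phi\psi))\cong H^i(S^n\times S^n,\mathrm{diagonal})=0.$$
So $V$ is exact, and the brane structure of $\Gamma(\phi\psi)$ extends uniquely to $V$. At infinity $V$ is the product of $\Delta$ with a curve that does not depend on $S$. Hence the structure induced on $\Gamma(\phi\tau_S\psi)$ is the preferred one, up to a shift that does not depend on $S$. Bosshard's theorem presents this graph as the cone of some morphism $m\colon P\to\Gamma(\phi\psi)$, for some grading on $P$.

To identify $m$ we count dimensions. Since $\tau_S$ preserves $S$, the Lagrangian $P$ meets each of the two graphs cleanly in one $n$-sphere. By Po\'zniak's theorem \cite{POZ}, both morphism spaces from $P$ to the graphs are isomorphic to $H^*(S^n)$ up to shift. The space $\Hom^*(P,P)\cong H^*(S^n\times S^n)$ has dimension four. By the long exact sequence of the cone, the map
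$$m\circ(\cdot)\colon\Hom^*(P,P)\to\Hom^*(P,\Gamma(\phi\psi))$$
has rank $(4+2-2)/2=2$. So it is surjective. Its source is concentrated in non-negative degrees and is spanned by the identity in degree zero. Hence the target starts in degree zero, where it is spanned by $m$. Rescaling $m$ does not change its cone.
\end{proof}

\begin{prop}\label{prop:trivial}
Let $S,S'\subset X$ be Lagrangian spheres which, over every field, are isomorphic in $\cF(X)$ up to shift. Then every element of the normal closure of $\tau_S^{-1}\tau_{S'}$ in $\Symp_c(X)$ is Floer-trivial.
\end{prop}

\begin{proof}
Fix a field and $\phi,\psi\in\Symp_c(X)$. The twist $T_S$ depends only on the isomorphism class of $S$ up to shift. So Seidel's theorem gives
\begin{equation}\label{eq:obj}
\phi\tau_S\psi(L)\cong\phi\tau_{S'}\psi(L)
\end{equation}
for every closed exact brane $L$.

Let $P$ and $P'$ be the objects of Lemma \ref{lem:cone} for $S$ and $S'$. By the K\"unneth functor \cite{GPS} they are isomorphic up to shift. The shift is zero because of the way the gradings are normalized. The isomorphism takes $m'$ to a non-zero multiple of $m$, so the cones agree:
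\begin{equation}\label{eq:graph}
\Gamma(\phi\tau_S\psi)\cong\Gamma(\phi\tau_{S'}\psi).
\end{equation}

An element of the normal closure is a product of conjugates of $\tau_S^{-1}\tau_{S'}$ and $\tau_{S'}^{-1}\tau_S$. By \eqref{eq:obj} and \eqref{eq:graph}, deleting one of these factors changes neither the action on isomorphism classes nor the isomorphism class of the graph. Deleting all of them leaves the identity.
\end{proof}

\section{Mapping Class Groups}\label{sec5}
Let $W$ be the manifold of Proposition \ref{prop:W}. We choose the twists $\tau_0,\tau_1$ with support in $W_0$.

\subsection{Freeness}
In $\widetilde W$ put $r_i(L)=\rk_b(S_i,L)$ and $d=\rk_b(S_0,S_1)$. By Proposition \ref{prop:HF} we have $d\geq4$. A word $w$ in $\tau_0,\tau_1$ has a lift $\widetilde w$ which acts as $w$ on both copies of $W_0$ and is the identity elsewhere. On our chosen copy, $\widetilde w$ is the same word in the twists of $S_0,S_1\subset\widetilde W$.

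\begin{lem}\label{lem:pp}
Let $w=\tau_{i_p}^{k_p}\cdots\tau_{i_1}^{k_1}$, where $p\geq1$, all exponents are non-zero and consecutive indices differ. Put $L=S_{1-i_1}$. Then
$$\max\big(r_0(\widetilde wL),r_1(\widetilde wL)\big)>3^p\,d.$$
\end{lem}

\begin{proof}
Suppose that a sphere $K$ satisfies $r_i(K)>r_{1-i}(K)$, and let $K'=\tau_i^k(K)$ with $k\neq0$. By Corollary \ref{cor:ineq} we have $r_i(K')=r_i(K)$ and
$$r_{1-i}(K')\geq d\,r_i(K)-r_{1-i}(K)>3\,r_i(K).$$
So $K'$ satisfies the same hypothesis with the indices exchanged, and the larger of the two ranks has more than tripled. The induction starts with $r_{i_1}(L)=d>2=r_{1-i_1}(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The claims about $H^2$ and Floer cohomology are Propositions \ref{prop:W} and \ref{prop:HF}. Suppose that a word $w$ as in Lemma \ref{lem:pp} is symplectically isotopic to the identity. We do not assume that the isotopy has compact support.

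Lift the isotopy to $\widetilde W$, starting at the identity. It ends at $\widetilde w$ or at $\iota\widetilde w$, where $\iota$ is the deck transformation. So $L$ is Lagrangian isotopic to $\widetilde wL$ or to $\iota\widetilde wL$. The invariant $\max(r_0,r_1)$ equals $d$ on $L$ and is larger than $d$ on $\widetilde wL$. It vanishes on $\iota\widetilde wL$, since this sphere lies in the other copy of $W_0$. Both possibilities are contradictory.
\end{proof}

\subsection{Triviality}
\begin{proof}[Proof of Theorem \ref{thm2}]
By Proposition \ref{prop:HF}, the space $HF^*(S_0,S_1)$ in $W$ has dimension $r$ over every field.

If $r=0$, Seidel's theorem gives $\tau_0(S_1)\cong T_{S_0}(S_1)\cong S_1$. The twist in $\tau_0(S_1)$ is $\tau_0\tau_1\tau_0^{-1}$. By Proposition \ref{prop:trivial}, the normal closure of $\tau_1^{-1}\tau_0\tau_1\tau_0^{-1}$ is Floer-trivial. It contains the commutator subgroup of $F_2$.

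If $r=1$, then $T_{S_0}(S_1)$ and $T_{S_1}^{-1}(S_0)$ are, up to shift, both the cone of a generator of $HF^*(S_0,S_1)$, compare \cite{ST}. Hence $\tau_1\tau_0(S_1)\cong S_0$ up to shift. Proposition \ref{prop:trivial} now applies to the relator
$$\tau_0^{-1}\cdot(\tau_1\tau_0)\,\tau_1\,(\tau_1\tau_0)^{-1},$$
which is the braid relation.

In both cases we obtain a non-trivial normal subgroup of infinite index in $F_2$. Such a subgroup is free of infinite rank.

Finally, let $r=0$. The intersection number of $S_0$ and $S_1$ is, up to sign, the Euler characteristic of their Floer cohomology, so it is zero. As $W_0$ is simply connected and $n\geq3$, the Whitney trick gives a compactly supported smooth isotopy $\theta_t$, starting at the identity, with $\theta_1(S_1)\cap S_0=\emptyset$. After shrinking the supports of the twists, $\theta_1\tau_1\theta_1^{-1}$ and $\tau_0$ have disjoint supports. So $\tau_0$ and $\tau_1$ commute in the smooth mapping class group.
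\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The spheres are isomorphic because $\tau_0(S_1)\cong S_1$. Each of them is smoothly isotopic to $\tau_0^k(\theta_1S_1)=\theta_1S_1$. Their twists are the elements $\tau_0^k\tau_1\tau_0^{-k}$, which form a free basis of the normal closure of $\tau_1$ in $F_2$.
\end{proof}

\begin{rem}\label{rem:sc}
The same proofs work in the simply connected manifold $W_0$, with $(W_0,b_0)$ in place of $(\widetilde W,b)$. So Theorems \ref{thm1} and \ref{thm2} hold for $W_0$, except for the vanishing of $H^2$. We do not know an example that is simply connected and has vanishing second cohomology.
\end{rem}

\subsection{Entropy}
\begin{proof}[Proof of Corollary \ref{cor2}]
The triviality statements are part of Theorem \ref{thm2}. Let $\phi$ represent the commutator, and let $\widetilde\phi$ be its compactly supported lift to $\widetilde W$. By Lemma \ref{lem:pp}, the sphere $L_k=\widetilde\phi^{\,k}(S_0)$ satisfies $\max_i r_i(L_k)>3^{4k}$.

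We turn this into volume growth by the Crofton argument of \cite{CGG}. Choose functions $u_1,\ldots,u_l$ on $S_i$ whose differentials span every cotangent space. For $v$ in a small ball $B\subset\IR^l$, let $S_i^v$ be the graph of $\sum_jv_j\,du_j$ in a Weinstein neighbourhood of $S_i$. The evaluation map $B\times S_i\to\widetilde W$ is a submersion. So $S_i^v$ is transverse to $L_k$ for almost every $v$, and the coarea formula gives
$$\vol(B)\,r_i(L_k)\leq\int_B\#(S_i^v\cap L_k)\,dv\leq c\,\vol(L_k)$$
with $c$ independent of $k$. By Yomdin's theorem \cite{YOM}, the exponential growth rate of $\vol(L_k)$ is at most the topological entropy of $\widetilde\phi$. This entropy equals that of $\phi$, because the cover is finite.
\end{proof}

\appendix
\section{An inequality for spherical twists}
The following inequality is due to Keating \cite[Proposition 7.4]{KEA} for Fukaya categories over $\IF_2$. Algebraic versions were given by Volkov \cite{VOL}, Barbacovi and Kikuta \cite{BK}, and Savelyeva \cite{SAV}. We include a short proof, which starts in the same way as the last of these.

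Let $\mathcal A$ be a $\IZ$-graded $A_\infty$-category over a field $\IK$, with finite-dimensional cohomological morphism spaces. For objects of $D\mathcal A$ put $\rk(A,B)=\dim\Hom^*(A,B)$.

\begin{lem}\label{lem:alg}
Suppose that $\Hom^*(S,S)\cong H^*(S^n;\IK)$ with $n\geq2$. For all objects $A,B$ and all $k>0$ we have $\rk(S,T_S^kA)=\rk(S,A)$ and
$$\rk(B,T_S^kA)+\rk(B,A)\geq\rk(B,S)\,\rk(S,A).$$
\end{lem}

\begin{proof}
The product $\Hom^*(S,A)\otimes\Hom^*(S,S)\to\Hom^*(S,A)$ is surjective. So the canonical map $A\to T_SA$ induces zero on $\Hom^*(S,-)$, and $\rk(S,T_SA)=\rk(S,A)$. This gives the first claim.

Complete the composite of the canonical maps to an exact triangle $P\to A\to T_S^kA$. Then $\rk(S,P)=2\rk(S,A)$. By the octahedral axiom, $P$ lies in the triangulated subcategory generated by $S$.

By \cite{KYZ}, this subcategory is equivalent to the derived category of dg modules over $\IK[x]$, $|x|=1-n$, with finite-dimensional cohomology. The object $S$ corresponds to $\IK$, and every object is a direct sum of shifts of the modules $E_j=\IK[x]/(x^j)$, $j\geq1$. Since $\rk(S,E_j)=2$, the object $P$ has exactly $\rk(S,A)$ such summands.

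Put $E_0=0$. Up to shifts there are short exact sequences
$$0\to E_j\to E_{j-1}\oplus E_{j+1}\to E_j\to0.$$
They show that the sequence $j\mapsto\rk(B,E_j)$ is concave. It is non-negative for all $j$, hence non-decreasing. So $\rk(B,E_j)\geq\rk(B,S)$ for $j\geq1$, and
\[
\rk(B,T_S^kA)+\rk(B,A)\geq\rk(B,P)\geq\rk(B,S)\,\rk(S,A).\qedhere
\]
\end{proof}

\end{document}
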